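\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title{Pointwise Bound for $\ell$-torsion in Class Groups of Elementary Abelian Extensions: A Second Term in the Saving}
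\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be a $(\Z/p\Z)^r$-extension of a number field. For $p=2$ and every $\ell>1$, we bound the $\ell$-torsion in the class group of $L$ by $O(\Disc(L)^{1/2-\delta+\epsilon})$ with $\delta=\frac1{2\ell}+c\,\ell^{-3/2}(\log\ell)^{-3}$, where $c>0$ is absolute. For odd $p$ we obtain $\delta=\frac1{2\ell}$ for every $\ell$, together with a second term of larger order than $\ell^{-2}$ as $\ell\to\infty$. The bounds are pointwise, and the savings do not depend on $r$. The proofs use the quasi-Riemann hypothesis, the determinant method, and the unit equation over function fields.
\end{abstract}

\section{Introduction}
Our subject is the following conjecture, which goes back to \cite{BS,Duke,Zhang}.

\begin{conjecture}[$\ell$-torsion Conjecture]\label{conj}
For integers $\ell,n>1$, every number field $F$ of degree $n$ satisfies
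$$|\Cl_F[\ell]|\ll_{\ell,n,\epsilon}\Disc(F)^{\epsilon}.$$
\end{conjecture}

The whole class group has size $O(\Disc(F)^{1/2+\epsilon})$. If the $\ell$-torsion is $O(\Disc(F)^{1/2-\delta+\epsilon})$, we call $\delta$ a \emph{saving}. Ellenberg and Venkatesh \cite{EV} showed that small split primes give a saving, and deduced $\delta=\frac1{2\ell(n-1)}$ from GRH. Wang \cite{Wang} proved an unconditional saving for all $(\Z/p\Z)^r$-extensions with $r>1$. It is independent of $r$ and has order $\ell^{-2}$; for $p=2$ and $r>2$ over $\Q$ it is $1/(48\ell^2+12\ell)$.

Small split primes are now supplied by the quasi-Riemann hypothesis, proved for Dirichlet $L$-functions in \cite{OAI} and for Dedekind zeta functions by Liu \cite{Liu}. See Frei, Sofos and Widmer \cite{FSW} for its applications to class groups. Combined with \cite{EV} and with Wang's reduction to subfields of degree $p$, it gives the saving
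\begin{equation}\label{eqn:known}
\frac{1}{2\ell(p-1)}
\end{equation}
for every $(\Z/p\Z)^r$-extension. More is known over $\Q$ in two cases with $p\nmid\ell$. For $(\ell,p)=(2,3)$ the saving $0.2215\ldots$ follows from \cite{BSTTTZ}, and for $(\ell,p)=(3,2)$ the saving $0.1806\ldots$ follows from Chan and Koymans \cite{CK}. We prove the following.

\begin{theorem}[Theorems \ref{thm:odd} and \ref{thm:even}]\label{thm:main}
Let $k$ be a number field, $A=(\Z/p\Z)^r$ with $r\ge1$, and $\ell>1$. Every $A$-extension $L/k$ satisfies
$$|\Cl_L[\ell]|\ll_{k,A,\ell,\epsilon}\Disc(L)^{1/2-\delta+\epsilon}$$
with the following saving.
\begin{enumerate}
\item If $p=2$, then for an absolute constant $c>0$,
$$\delta=\frac1{2\ell}+\frac{c}{\ell^{3/2}(\log\ell)^3}.$$
\item If $p$ is odd, put $n=p[k:\Q]$ and $t=\binom{2n-1}{n}+1$. Then for a constant $c_n>0$ depending only on $n$,
$$\delta=\frac1{2\ell}+\frac{\lfloor c_n\ell^{1/t}\rfloor}{2\ell^2}.$$
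\end{enumerate}
\end{theorem}

This improves (\ref{eqn:known}) for every $\ell$ and $p$. The main point is the order of the second term. For $\Q(\sqrt d)$, going past $\frac1{2\ell}$ leads to the equation
\begin{equation}\label{eqn:intro}
x^2-dv^2=\pm4(aa')^\ell,\qquad a,a'\le Y,\qquad 0<|v|\ll Y^{\ell}|d|^{-1/2},
\end{equation}
and one saves a factor $Y$ if there are at most about $Y$ solutions. In \cite{CK}, for $\ell=3$, the solutions are counted for one $v$ at a time. Even if each $v$ were known to give $O(|d|^\epsilon)$ solutions, summing over $v$ would only yield $\frac1{2(\ell-1)}=\frac1{2\ell}+O(\ell^{-2})$. Theorem \ref{thm:main} exceeds this value for every $p$ once $\ell$ is large.

\begin{remark}
The theorem falls far short of Conjecture \ref{conj}, and its leading term is still $\frac1{2\ell}$. The constants $c$ and $c_n$ are very small, so the second term matters only for very large $\ell$. In particular \cite{CK} remains stronger for $(\ell,p)=(3,2)$ over $\Q$. The preprints \cite{OAI,Liu} enter only through Lemma \ref{lem:primes}, and \cite{OAI} suffices when $k=\Q$.
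\end{remark}

We work with ideals of norm about $Y$ in a subfield $K$ of degree $p$ over $k$, where $Y^{\ell-\kappa}\approx\Disc(K)^{1/2}$. The aim is to make $\kappa$ large.
\begin{itemize}
\item If the $\ell$-torsion is too large, the $\ell$-th powers of these ideals collide in the class group. Several collisions in one class give an equation of degree about $\ell$ between the norms, with auxiliary unknowns of size $Y^{O(\kappa)}$. We obtain $Y^{1-o(1)}$ solutions.
\item For $\kappa>1$ there are too few solutions to fix the auxiliary unknowns by pigeonholing. We keep them as variables and apply the determinant method repeatedly. The unit equation over function fields shows that every subvariety carrying many solutions has degree $\gg\ell$.
\item For $p=2$, a collision between $\fa$ and $\fa'$ depends only on $\bar\fa\fa'$. Factoring this ideal in other ways moves the same collision to other classes. Each move gives a new equation, and the degrees multiply. This allows $\kappa$ almost as large as $\sqrt\ell$.
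\end{itemize}

Section \ref{sec:alg} recalls Wang's reduction and proves the degree estimate. Section \ref{sec:an} treats primes and the determinant method, and section \ref{sec:EV} adapts the lemma of Ellenberg and Venkatesh. Odd $p$ is treated in section \ref{sec:odd} and $p=2$ in section \ref{sec:even}. These last two sections are independent of each other.

\section{Notations}
\noindent
$k$: the base field\\
$O_K$, $\Disc(K)$, $\Reg_K$: the ring of integers, absolute value of the discriminant, and regulator of $K$\\
$\Nm$, $\Tr$: norm and trace to $\Q$\\
$\|z\|$: the largest absolute value of a conjugate of $z$\\
$H(z)$: the quantity $\|z\|^{[k:\Q]}$\\
$k(W)$: the function field of a variety $W$; varieties are reduced and irreducible over $k$\\
$\deg f$: the number of poles, with multiplicity, of a function $f$ on a smooth projective curve\\

Unless a subscript says otherwise, implied constants may depend on $k$, $\ell$, $\epsilon$, the degrees of the fields, and the parameters $m$, $h$, $\kappa$ introduced below. Discriminants are assumed large in terms of these quantities.

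\section{Algebraic Theory}\label{sec:alg}
\subsection{Reduction to Degree $p$}
\begin{lemma}[\cite{Wang}]\label{lem:reduce}
Fix $k$ and $p$. Suppose that for each $\ell>1$ prime to $p$, the cyclic extensions of $k$ of degree $p$ have saving $\delta(\ell)$, where $\delta$ is a function with $\frac1{2\ell}\le\delta(\ell)\le\frac1\ell$ for all $\ell>1$. Then the $(\Z/p\Z)^r$-extensions of $k$ have saving $\delta(\ell)$ for all $r\ge1$ and all $\ell>1$.
\end{lemma}
\begin{proof}
Let $K_i$ run over the subfields of $L$ of degree $p$ over $k$. For $p\nmid\ell$, the product formulas of \cite[section 3]{Wang} give
$$|\Cl_L[\ell]|\asymp\prod_i|\Cl_{K_i}[\ell]|,\qquad \Disc(L)\asymp\prod_i\Disc(K_i),$$
and the claim follows. If $p\mid\ell$, the $p$-part of $\Cl_L[\ell]$ is $O(\Disc(L)^\epsilon)$ by genus theory \cite{KW}. The prime-to-$p$ part $\ell'$ of $\ell$ is either $1$ or satisfies $\delta(\ell')\ge1/\ell\ge\delta(\ell)$.
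\end{proof}

\subsection{Degree Analysis}
Let $E$ be a field of characteristic $0$, and let $F=E(z_1,\dots,z_s)$ with all $z_i\ne0$. Denote by $\Delta$ the largest degree $[F:E(T)]$, as $T\subset\{z_1,\dots,z_s\}$ runs over transcendence bases of $F/E$.

\begin{lemma}\label{lem:slice}
Let $f\in F$ be transcendental over $E$. Then $F$ embeds over $E$ in the function field of a curve over an algebraically closed field $\Omega\supset E$, such that $f$ is non-constant, $\deg z_i\le\Delta$ for all $i$, and the genus satisfies
$$g\le\min\{s,\deg f\}\cdot\Delta\deg f.$$
\end{lemma}
\begin{proof}
Choose $T'\subset\{z_1,\dots,z_s\}$ completing $f$ to a transcendence basis. Let $E'$ be the algebraic closure of $E(T')$ in $F$, and let $\Omega$ be an algebraic closure of $E'$. Then $F\otimes_{E'}\Omega$ is the function field of a curve $C$, and $\deg z=[F:E'(z)]$ for $z\in F\setminus E'$. If $z_i$ is non-constant, then $T'\cup\{z_i\}$ is a transcendence basis, so $\deg z_i\le\Delta$.

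The extension $\Omega(C)/\Omega(f)$ has degree $\deg f$, so it is generated by at most $\min\{s,\deg f\}$ of the $z_i$. A linear combination $z$ of these is a primitive element, and $\deg z\le\min\{s,\deg f\}\Delta$. Riemann's inequality \cite[Corollary 3.11.4]{Sti} gives $g\le\deg f\cdot\deg z$.
\end{proof}

We recall the theorem of Brownawell--Masser \cite{BM} and Voloch \cite{Vol}. Let $y_1,\dots,y_t$ be nonzero functions on a curve of genus $g$ over $\Omega$, with all zeros and poles in a finite set $S$. If $\sum y_i=0$ and no nonempty proper subsum vanishes, then
\begin{equation}\label{eqn:BM}
\deg(y_2/y_1)\le\tfrac12(t-1)(t-2)(|S|+2g).
\end{equation}

\begin{lemma}\label{lem:degree}
Let $y_1,\dots,y_t\in F^\times$ be monomials in the $z_i$ with coefficients in $E$. Suppose that $\sum y_i=0$ and that no nonempty proper subsum vanishes. Suppose also that $y_2/y_1=\lambda yf^\ell$, where $\lambda\in E$, the element $y$ is a product of at most four factors $z_i^{\pm1}$, and $f\in F$ is transcendental over $E$. Then
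$$\Delta\ge\ell/(2st^2+4).$$
\end{lemma}
\begin{proof}
On the curve of Lemma \ref{lem:slice}, the $z_i$ have at most $2s\Delta$ zeros and poles in total, and $g\le s\Delta\deg f$. By (\ref{eqn:BM}),
$$\ell\deg f-4\Delta\le\deg(y_2/y_1)\le t^2(s\Delta+s\Delta\deg f).$$
Now divide by $\deg f\ge1$.
\end{proof}

\section{Analytic Theory}\label{sec:an}
\subsection{Split Primes}
We use the quasi-Riemann hypothesis in the following form \cite[Corollary 19.2]{Liu}: there is a constant $B<1$ such that no Dedekind zeta function vanishes in $\operatorname{Re}s>B$. For abelian fields this holds with $B=7/8$ by \cite{OAI}.

\begin{lemma}\label{lem:primes}
Let $F$ be a number field of degree $n$. If $P\ge\Disc(F)^\epsilon$ and $P$ is large in terms of $n$ and $\epsilon$, then $\gg_nP/\log P$ rational primes in $(P,2P]$ split completely in $F$.
\end{lemma}
\begin{proof}
The Galois closure $\tilde F$ has $\log\Disc(\tilde F)\ll_n\log\Disc(F)$. The explicit formula \cite{LO} and the zero-free half-plane give
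$$\psi_{\tilde F}(x)=x+O_n\big(x^B\log^2(x\Disc(F))\big)$$
for its Chebyshev function. For $x\asymp P$, ramified primes, primes of higher degree and proper prime powers contribute $o(P)$.
\end{proof}

\subsection{Determinant Method}
The method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB02} gives the following covering theorem, due in this generality to Broberg \cite{Bro}; see also \cite{Sal,Chen}. Heights are relative to $k$, so that $(1:z_1:\dots:z_N)$ with $z_i\in O_k$ has height at most $\max_i\{1,H(z_i)\}$.

\begin{theorem}[\cite{Bro,Chen}]\label{thm:cover}
Let $V\subset\mathbb P^N_k$ be a variety of dimension $d\ge1$ and degree $e$, and let $U\ge1$. The $k$-points of $V$ of height at most $U$ lie on $O(U^{(d+1)e^{-1/d}+\epsilon})$ hypersurfaces of degree $O(1)$, none containing $V$. The constants depend only on $k,N,e,\epsilon$.
\end{theorem}

We need a version with weights. Give each coordinate $z$ of $\mathbb A^N$ a positive integer weight $w(z)$.

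\begin{definition}\label{def:good}
Let $W\subset\mathbb A^N_k$ be a variety. Given a set $J$ of coordinates and a nonempty transcendence basis $T\subset J$ of the subfield $k(J)\subset k(W)$, put
$$\mu=[k(J):k(T)]\prod_{z\in T}w(z)^{-1}.$$
We call $W$ \emph{$\eta$-good} if $(|T|+1)\mu^{-1/|T|}\le\eta$ for some choice of $J$ and $T$.
\end{definition}

The next lemma is an induction on dimension of the kind used by Salberger and Wooley \cite{SW}, who also combine it with lower bounds for the degrees of subvarieties.

\begin{lemma}\label{lem:count}
Let $Y,Z\ge1$, and let $X\subset\mathbb A^N_k$ be defined by $O(1)$ equations of degree $O(1)$. Let $\cZ\subset X\cap O_k^N$ be a set on which $H(z)\ll Y^{w(z)}$ for every coordinate $z$. Suppose that every variety $W\subset X$ meeting $\cZ$ has dimension at most $d_0$, and either is $\eta$-good or satisfies $|W\cap\cZ|\ll Z$ with a constant that may also depend on $\deg W$. Then
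$$|\cZ|\ll ZY^{d_0\eta+\epsilon},$$
uniformly in the coefficients of the equations.
\end{lemma}
\begin{proof}
Let $W$ be $\eta$-good, with $J,T,\mu$ as above and $d=|T|$. Let $\omega$ be a common multiple of the weights. Map $W$ to projective space by all monomials in $J$ of weight at most $\omega$, including $1$, and let $V$ be the closure of the image. Then $k(V)=k(J)$, and $\deg V$ is bounded in terms of $\deg W$, $N$ and $\omega$.

A monomial in $J$ of weight at most $\omega(j-N)$ is a product of at most $j$ powers of single coordinates, each of weight at most $\omega$. It therefore comes from a form of degree $j$ on $V$. Fix monomials forming a basis of $k(J)$ over $k(T)$, and multiply them by monomials in $T$. As $j\to\infty$ this gives $(1+o(1))\mu(\omega j)^d/d!$ forms of degree $j$ that are linearly independent on $V$. Hence $\deg V\ge\mu\omega^d$.

The images of the points of $W\cap\cZ$ have height $O(Y^\omega)$. By Theorem \ref{thm:cover} and B\'ezout's theorem, $W\cap\cZ$ is covered by $O(Y^{\eta+\epsilon})$ proper subvarieties of $W$, of degree bounded in terms of $\deg W$ and the fixed parameters. Induction on dimension now gives $|W\cap\cZ|\ll ZY^{(\eta+\epsilon)\dim W}$ for every $W\subset X$, with a constant depending on $\deg W$. Apply this to the components of $X$, whose number and degrees are bounded.
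\end{proof}

\section{Ellenberg--Venkatesh with Collisions}\label{sec:EV}
In this section $K$ has degree $n>1$ and discriminant $D=\Disc(K)$. The first lemma is the pigeonhole argument of \cite{EV}. The idea of allowing collisions and counting them appears in \cite{HBP,FW,KT,CK}, and the use of composite ideals appears in \cite{HB24}.

\begin{lemma}\label{lem:cells}
The nonzero ideals of $O_K$ can be partitioned into $M=M(K)$ sets, called \emph{cells}, such that
\begin{equation}\label{eqn:cells}
|\Cl_K[\ell]|\ll D^{1/2+\epsilon}/M,
\end{equation}
and such that for $\fa,\fb$ in one cell, $(\fb/\fa)^\ell$ has a generator $\gamma$ with $\|\gamma\|\le2(\Nm\fb/\Nm\fa)^{\ell/n}$.
\end{lemma}
\begin{proof}
Fix a representative $\fc$ of each of the $|\Cl_K|/|\Cl_K[\ell]|$ classes that are $\ell$-th powers, and write $\fa^\ell=\alpha\fc$. The vector $(\log|\sigma\alpha|-\frac1n\log|\Nm\alpha|)_\sigma$ is well defined modulo the logarithmic unit lattice, so it lies in a torus of volume $\asymp\Reg_K$. Nonzero vectors of this lattice have length $\gg_n1$. Hence the torus splits into $O(\Reg_K)$ pieces of diameter at most $\log2$ in the supremum norm. Define the cell of $\fa$ by $\fc$ and by the piece. Then (\ref{eqn:cells}) follows from $|\Cl_K|\Reg_K\ll D^{1/2+\epsilon}$.
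\end{proof}

For a fractional ideal $\fc$, let $\nu(\fc)$ be the number of $x\in\fc$ with $\|x\|\le1$, and let $\lambda_1\le\dots\le\lambda_n$ be the successive minima for $\|\cdot\|$. By the geometry of numbers,
\begin{equation}\label{eqn:minima}
\nu(\fc)\asymp\prod_i\max\{1,\lambda_i^{-1}\},\qquad \prod_i\lambda_i\asymp D^{1/2}\Nm\fc .
\end{equation}
The next lemma imitates the proof that a general effective divisor of degree at most $g$ on a curve of genus $g$ does not move.

\begin{lemma}\label{lem:lattice}
Let $P\ge D^\epsilon$ and $Y=P^m$. Let $\cP_1,\dots,\cP_m$ be disjoint sets, each of $\gg P/\log P$ primes in $(P,2P]$ that split completely in $K$. Fix one prime $\fp_q$ above each such $q$. Then $\gg Y(\log Y)^{-m}$ of the ideals $\fa=\fp_{q_1}\cdots\fp_{q_m}$ with $q_i\in\cP_i$ satisfy
$$\nu(\fa^{-\ell})\ll1+P^{n\ell}Y^\ell D^{-1/2}.$$
\end{lemma}
\begin{proof}
Let $\fc\supset O_K$ satisfy $\lambda_n(\fc)>CP^\ell$, where $C$ is a large constant. We claim that $\nu(\fp_q^{-\ell}\fc)=\nu(\fc)$ for all but $O(1)$ of our primes $q$.

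Let $\mathfrak d$ be the different. By transference, the trace dual $(\fc\mathfrak d)^{-1}$ contains $\xi\ne0$ with $n\|\xi\|<(2P)^{-\ell}$. The integral ideal $\xi\fc\mathfrak d$ has norm at most $D$, so only $O(1)$ of the $\fp_q$ divide it. Take any other $\fp_q$, and take $x\in\fp_q^{-\ell}\fc$ with $\|x\|\le1$. Then $\Tr(\xi x)\in q^{-\ell}\Z$ has absolute value less than $q^{-\ell}$, so it vanishes. This trace is the sum of the images of $\xi x$ in the $n$ completions $\Q_q$ of $K$. The images at primes other than $\fp_q$ are integral, so the remaining one is too. Since $\ord_{\fp_q}\xi=-\ord_{\fp_q}\fc$, we get $x\in\fc$. This proves the claim.

Now start from $\fc=O_K$ and multiply successively by $\fp_{q_1}^{-\ell},\fp_{q_2}^{-\ell},\dots$, avoiding the exceptional primes as long as $\lambda_n>CP^\ell$. If this inequality holds throughout, then $\nu(\fa^{-\ell})=\nu(O_K)\ll1$. Otherwise $\lambda_n(\fa^{-\ell})\le CP^\ell$, and (\ref{eqn:minima}) gives $\nu(\fa^{-\ell})\ll P^{n\ell}Y^\ell D^{-1/2}$.
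\end{proof}

\section{Odd $p$}\label{sec:odd}
The argument of this section does not use the Galois group, so we give it for all fields of a given degree.

\subsection{Savings in Degree $n$}
\begin{theorem}\label{thm:degree-n}
Given $n>1$, put $t=\binom{2n-1}{n}+1$. There is $0<c_n\le1/n$ such that, for every $\ell>1$ and every number field $K$ of degree $n$,
$$|\Cl_K[\ell]|\ll\Disc(K)^{\frac12-\frac1{2(\ell-\kappa)}+\epsilon},\qquad\kappa=\lfloor c_n\ell^{1/t}\rfloor.$$
\end{theorem}
\begin{proof}
In this proof the base field is $\Q$. Let $D=\Disc(K)$, fix a large integer $m$, and define $P$ and $Y=P^m$ by
$$P^{n\ell}Y^{\ell-\kappa}=D^{1/2}.$$
Lemmas \ref{lem:primes} and \ref{lem:lattice} give a set $\cA$ of $\gg Y(\log Y)^{-m}$ ideals $\fa$, with distinct norms $\asymp Y$, such that $\nu(\fa^{-\ell})\ll Y^\kappa$. By (\ref{eqn:cells}), and since $m$ is arbitrary, it suffices to prove $M\gg|\cA|$.

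The members of $\cA$ in the cell of $\fa\in\cA$ give distinct elements $\gamma\in\fa^{-\ell}$ with $\|\gamma\|\ll1$. There are $O(\nu(\fa^{-\ell}))$ such elements, which settles the case $\kappa=0$. So let $\kappa\ge1$, and suppose that $M\le|\cA|/(2t)$. Then $\cA$ contains at least $|\cA|/(2t)$ disjoint sets $\{\fa_1,\dots,\fa_t\}$, each within one cell.

\medskip\noindent\emph{The equation.} For such a set, put $a_i=\Nm\fa_i$, and let $\gamma_i\in\fa_1^{-\ell}$ generate $(\fa_i/\fa_1)^\ell$ with $\|\gamma_i\|\ll1$. In a reduced basis of $\fa_1^{-\ell}$, the coordinates of $\gamma_i$ are $O(\lambda_1^{-1})$, which is $O(Y^\kappa)$ by (\ref{eqn:minima}). The norm is a form of degree $n$ in these coordinates, and there are $t-1$ monomials of that degree. By Cramer's rule, the $t$ vectors of monomials satisfy a nontrivial integral relation with coefficients $O(Y^{nt\kappa})$. The numbers $\Nm\gamma_i=\pm(a_i/a_1)^\ell$ satisfy the same relation. Passing to a minimal vanishing subsum and relabelling, we get
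\begin{equation}\label{eqn:diag}
v_1a_1^\ell+\dots+v_{t'}a_{t'}^\ell=0,\qquad0<|v_i|\ll Y^{nt\kappa},\qquad2\le t'\le t,
\end{equation}
with no vanishing proper subsum. For some $t'$ this gives a set $\cZ$ of $\gg|\cA|$ solutions, with pairwise distinct $a_1$. Give the $a_i$ weight $1$ and the $v_i$ weight $nt\kappa$. Let $W$ be a subvariety of the hypersurface (\ref{eqn:diag}) that meets $\cZ$.

\medskip\noindent\emph{Case 1: $a_2/a_1\in\Q(W)$ is algebraic over $\Q$.} Then it takes a single value on $W\cap\cZ$. At a point of this set, let $\mathfrak e$ be the denominator of $\fa_2/\fa_1$, so that $\Nm\mathfrak e$ is the denominator of $a_2/a_1$. Let $\gamma$ generate $(\fa_2/\fa_1)^\ell$ with $\|\gamma\|\ll1$. The divisor of $\gamma$ contains exactly one prime above some completely split $q$, so $\gamma$ lies in no proper subfield. Thus $1,\gamma,\dots,\gamma^{n-1}$ are independent vectors of bounded length in $\mathfrak e^{-\ell(n-1)}$, and
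$$(\Nm\mathfrak e)^{\ell(n-1)}\gg D^{1/2}\ge Y^{\ell-\kappa}\ge Y^{\ell(n-1)/n}.$$
Since $\Nm\mathfrak e$ divides $a_1$, we get $|W\cap\cZ|\ll Y^{1-1/n}$.

\medskip\noindent\emph{Case 2: $a_2/a_1$ is transcendental.} No coordinate and no proper subsum of (\ref{eqn:diag}) vanishes in $\Q(W)$, because $W$ meets $\cZ$. Lemma \ref{lem:degree}, with $f=a_2/a_1$, gives a basis $T$ with $\mu\gg_n\ell\kappa^{-t}\ge c_n^{-t}$, where $J$ consists of all coordinates. As $|T|\le2t$, the variety $W$ is $\frac1{4nt}$-good if $c_n$ is small enough in terms of $n$.

\medskip
Lemma \ref{lem:count} with $d_0=2t$ gives $|\cZ|\ll Y^{1-1/(2n)+\epsilon}$. This contradicts $|\cZ|\gg|\cA|$.
\end{proof}

\subsection{Arbitrary Rank}
\begin{theorem}[Odd Exponent, Over $k$]\label{thm:odd}
Let $p$ be odd, let $n=p[k:\Q]$, and let $\kappa$ be as in Theorem \ref{thm:degree-n}. The $(\Z/p\Z)^r$-extensions of $k$ have saving $\frac1{2\ell}+\frac\kappa{2\ell^2}$.
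\end{theorem}
\begin{proof}
This number is at most $\frac1{2(\ell-\kappa)}$. Apply Theorem \ref{thm:degree-n} and Lemma \ref{lem:reduce}.
\end{proof}

\section{Even $p$}\label{sec:even}
Let $K/k$ be quadratic, with $D=\Disc(K)$ and nontrivial automorphism $\alpha\mapsto\bar\alpha$. Section \ref{ssec:tri} turns collisions into equations, and section \ref{ssec:large} contains the main argument. Section \ref{ssec:small} covers the bounded range of $\ell$ that the main argument misses.

\subsection{Equations from Collisions}\label{ssec:tri}
There is $\theta\in K^\times$ with $\bar\theta=-\theta$ such that
\begin{equation}\label{eqn:theta}
v(\alpha):=(\alpha-\bar\alpha)/\theta\in O_k\ \text{ for all }\alpha\in O_K,\qquad H(\theta^{-1})\ll D^{-1/2}.
\end{equation}
Indeed, for any $\theta\neq0$ with $\bar\theta=-\theta$, the set $v(O_K)$ is a fractional ideal of $k$, and $\theta v(O_K)$ generates the different of $K/k$. Scale $\theta$ by $k^\times$ so that $v(O_K)$ is integral of bounded norm. Then $|\Nm\theta|\asymp D$, and a further scaling by a unit of $k$ makes all conjugates of $\theta$ comparable in size.

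Fix an integer $m\ge1$ and a real number $\kappa>0$ with $2m\kappa<\ell$. Define $Y$ and $P$ by
$$Y^{\ell-\kappa}=D^{1/2},\qquad Y=P^m.$$
Consider the primes $q\in(P,2P]$ that split completely in the compositum of $K$ and the Hilbert class field of $k$. Above each $q$ fix a prime of $k$. It has a generator $\pi_q$ whose conjugates are all $\asymp P^{1/[k:\Q]}$ in absolute value, and $\pi_qO_K=\fp_q\bar\fp_q$. By Lemma \ref{lem:primes} we can divide these $q$ into disjoint sets $\cP_1,\dots,\cP_m$ so that
$$\cQ=\cP_1\times\dots\times\cP_m\quad\text{has}\quad|\cQ|\gg Y(\log Y)^{-m}.$$
By (\ref{eqn:cells}), the saving $\frac1{2(\ell-\kappa)}$ follows once we show $M\gg|\cQ|$.

For $\bq\in\cQ$, put $a(\bq)=\prod_i\pi_{q_i}$ and $\fa_0(\bq)=\prod_i\fp_{q_i}$. For $1\le j\le m$, let $\fa_j(\bq)$ be the latter product with its $j$-th factor conjugated. For $0\le j\le m$ we define a graph $\Gamma_j$ on $\cQ$. An \emph{edge} of $\Gamma_j$ is an ordered pair $(\bq,\bq')$ with $\bq\ne\bq'$ such that
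\begin{equation}\label{eqn:edge}
\big(\overline{\fa_j(\bq)}\,\fa_j(\bq')\big)^\ell=(\alpha)\quad\text{for some $\alpha$ with }H(\alpha)\le C_0Y^\ell.
\end{equation}
If $\fa_0(\bq)\ne\fa_0(\bq')$ lie in one cell, with $\gamma$ as in Lemma \ref{lem:cells}, we may take $\alpha=\gamma a(\bq)^\ell$. So for a suitable constant $C_0$, every such pair is an edge of $\Gamma_0$.

The following observation is what distinguishes $p=2$.

\begin{lemma}\label{lem:swap}
For $1\le j\le m$, exchanging the $j$-th entries of $\bq$ and $\bq'$ is a bijection from the edges of $\Gamma_0$ to those of $\Gamma_j$. Corresponding edges admit the same $\alpha$.
\end{lemma}
\begin{proof}
In both cases the $j$-th entries contribute $(\bar\fp_{q_j}\fp_{q'_j})^\ell$ to (\ref{eqn:edge}), and the other entries are unchanged.
\end{proof}

\begin{lemma}\label{lem:triangle}
Let $(\bq,\bq')$ and $(\bq,\bs)$ be distinct edges of $\Gamma_j$, with generators $\alpha$ and $\beta$. Put $a=a(\bq)$, $a'=a(\bq')$, $b=a(\bs)$ and
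$$x=\alpha+\bar\alpha,\qquad v_0=v(\alpha),\qquad v=v(\beta),\qquad v'=v(\alpha\bar\beta/a^\ell).$$
\begin{enumerate}
\item These are nonzero elements of $O_k$, with $H(x)\ll Y^\ell$ and $H(v_0),H(v),H(v')\ll Y^\kappa$.
\item We have $q_i\ne q_i'$ for every $i$.
\item The elements $u=\alpha\bar\alpha/(aa')^\ell$ and $u'=\beta\bar\beta/(ab)^\ell$ lie in a set of $O(1)$ units of $k$, and
\begin{gather}
v_0\beta=v\alpha+v'a^\ell,\label{eqn:linear}\\
x^2=\theta^2v_0^2+4u(aa')^\ell,\label{eqn:base}\\
uv^2(aa')^\ell+v'^2a^{2\ell}+xvv'a^\ell-u'v_0^2(ab)^\ell=0.\label{eqn:block}
\end{gather}
\item No nonempty proper subsum of (\ref{eqn:block}) vanishes.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $\alpha\bar\beta/a^\ell$ generates $(\overline{\fa_j(\bs)}\fa_j(\bq'))^\ell$ and has $H\ll Y^\ell$. The ideal in (\ref{eqn:edge}) differs from its conjugate whenever $\bq\ne\bq'$: if $q_i\neq q_i'$, exactly one of $\fp_{q_i},\bar\fp_{q_i}$ divides it. With (\ref{eqn:theta}) this proves 1.

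The norms of $v_0,v,v'$ are $O(P^{m\kappa})$, and $2m\kappa<\ell$. Hence each $\pi_q$ divides them to order less than $\ell/2$. If $q_i=q_i'$, then $\pi_{q_i}^\ell$ divides $\alpha$ and therefore $v_0$. This proves 2.

The elements $u,u'$ are units with bounded conjugates. Equation (\ref{eqn:base}) is immediate, and (\ref{eqn:linear}) is the identity
$$(\alpha-\bar\alpha)\beta=(\beta-\bar\beta)\alpha+(\alpha\bar\beta-\bar\alpha\beta).$$
Taking its norm to $k$ gives (\ref{eqn:block}).

All four terms of (\ref{eqn:block}) are nonzero, so a vanishing proper subsum would split them into two vanishing pairs. One pair omits the third term. After division by $a^\ell$, it consists of two of $uv^2a'^\ell$, $v'^2a^\ell$, $-u'v_0^2b^\ell$. Since $\bq,\bq',\bs$ are distinct, some $\pi_q$ divides one of these two to order at least $\ell$ and the other to order less than $\ell$. This proves 4.
\end{proof}

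\subsection{Savings for Large $\ell$}\label{ssec:large}
\begin{theorem}\label{thm:large}
Let $h=\lceil\log\ell\rceil$, and let $\kappa$ be a positive integer such that
\begin{equation}\label{eqn:R}
R:=\frac{\ell}{132\kappa^2}\ge(2184h^2)^3.
\end{equation}
Then every quadratic extension $K/k$ satisfies $|\Cl_K[\ell]|\ll D^{\frac12-\frac1{2(\ell-\kappa)}+\epsilon}$.
\end{theorem}
\begin{proof}
Take $m=12h$, so that $2m\kappa<\ell$ by (\ref{eqn:R}). Suppose that $M\le|\cQ|/(2m+1)$. By Cauchy--Schwarz, $\Gamma_0$ has at least $|\cQ|^2/M-|\cQ|\ge2m|\cQ|$ edges. In each $\Gamma_j$, at most $|\cQ|$ edges are the only edge leaving their initial vertex. By Lemma \ref{lem:swap}, at least $m|\cQ|$ edges $(\bq,\bq')$ of $\Gamma_0$ therefore have the following property: for every $1\le j\le m$, the corresponding edge of $\Gamma_j$ shares its initial vertex with a second edge of $\Gamma_j$.

\medskip\noindent\emph{The equations.} For each such $(\bq,\bq')$, fix a generator $\alpha$ and these $m$ further edges. Put
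$$a=a(\bq),\qquad a'=a(\bq'),\qquad a_j=a\,\pi_{q_j'}/\pi_{q_j}.$$
Apply Lemma \ref{lem:triangle} in each $\Gamma_j$. The element attached to the initial vertex is $a_j$, while $aa'$, $x$, $v_0$ and $u$ are the same for all $j$. We obtain (\ref{eqn:base}) and
\begin{equation}\label{eqn:system}
uv_j^2(aa')^\ell+v_j'^2a_j^{2\ell}+xv_jv_j'a_j^\ell-u_jv_0^2(a_jb_j)^\ell=0\qquad(1\le j\le m).
\end{equation}
Fix the units $u,u_1,\dots,u_m$ by pigeonholing. Let $X$ be defined by (\ref{eqn:base}) and (\ref{eqn:system}) in the coordinates
$$J_0=\{a,a',v_0,x\},\qquad J_j=\{a_j,b_j,v_j,v_j'\}\quad(1\le j\le m).$$
We have a set $\cZ\subset X$ of $\gg|\cQ|$ points, one for each remaining edge. Give $x$ weight $\ell$, give $v_0,v_j,v_j'$ weight $\kappa$, and give all other coordinates weight $1$.

Let $W\subset X$ be a variety meeting $\cZ$. No coordinate and no proper subsum of (\ref{eqn:system}) vanishes in $k(W)$. In particular $b_j$ is algebraic over $k(J_0,a_j,v_j,v_j')$. Also $x$ is algebraic over $k(a,a',v_0)$, so $\dim W\le3m+3\le39h$. Let $\tau$ be the transcendence degree of $k(a_1/a,\dots,a_m/a)\subset k(W)$.

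\medskip\noindent\emph{Case 1: $\tau\le3h$.} On $\cZ$ the ratio $a_j/a=\pi_{q_j'}/\pi_{q_j}$ takes at most $P^2$ values. It determines both $q_j$ and $q_j'$, because they are distinct. So the $m$ ratios determine the point of $\cZ$. The ratios lie on a subvariety of $\mathbb A^m$ of dimension $\tau$, whose degree $e$ is bounded in terms of $\deg W$ and $m$. Slicing by coordinate hyperplanes shows that such a variety contains at most $eP^{2\tau}$ points of a product of sets of size at most $P^2$. Hence
$$|W\cap\cZ|\le eP^{6h}=eY^{1/2}.$$

\medskip\noindent\emph{Case 2: $\tau>3h$.} Put $F_0=k(J_0)$, and take a transcendence basis $T_0\subset\{a,a',v_0\}$ of it. For $i=1,\dots,h$, choose $j_i$ with $a_{j_i}$ transcendental over $F_{i-1}$, and put $F_i=F_{i-1}(J_{j_i})$. This choice is possible, since $F_{i-1}$ contains $a$ and has transcendence degree at most $3i<\tau$.

Apply Lemma \ref{lem:degree} to $F_i/F_{i-1}$ and to equation $j_i$ of (\ref{eqn:system}), with $s=t=4$, $f=a_{j_i}^2$ and $y=(v_{j_i}'/v_{j_i})^2$. It gives a transcendence basis $T_i\subset J_{j_i}$ with
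$$[F_i:F_{i-1}(T_i)]\ge\ell/132.$$
The union $T=T_0\cup\dots\cup T_h$ is a transcendence basis of $F_h/k$, and $1\le|T|\le3h+3$. Adjoining independent transcendentals does not change the degree of a finite extension, so
$$[F_h:k(T)]=[F_0:k(T_0)]\prod_{i=1}^h[F_i:F_{i-1}(T_i)]\ge(\ell/132)^h.$$
The weights of the members of $T$ have product at most $\kappa^{2h+1}$. Since $R\kappa\le\ell\le8^{h+1}$, the quantity in Definition \ref{def:good} satisfies
$$\mu\ge R^h/\kappa\ge(R/8)^{h+1}.$$
Therefore $(|T|+1)\mu^{-1/|T|}\le(3h+4)(R/8)^{-1/3}\le14hR^{-1/3}$, and $W$ is $\eta$-good for $\eta=14hR^{-1/3}$.

\medskip
By (\ref{eqn:R}) we have $39h\eta\le1/4$. Lemma \ref{lem:count} with $Z=Y^{1/2}$ gives $|\cZ|\ll Y^{3/4+\epsilon}$, which contradicts $|\cZ|\gg|\cQ|$. Hence $M\gg|\cQ|$.
\end{proof}

\begin{remark}
Each equation in (\ref{eqn:system}) contributes a factor $\ell$ to the degree and two coordinates of weight $\kappa$. This is why the proof stops below $\kappa=\sqrt\ell$. Improving the leading term $\frac1{2\ell}$ would require $\kappa\gg\ell$, which we have not been able to reach.
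\end{remark}

\subsection{Savings for Small $\ell$}\label{ssec:small}
\begin{theorem}\label{thm:small}
There is an absolute constant $\kappa>0$ such that, for every $\ell>1$, every quadratic extension $K/k$ satisfies $|\Cl_K[\ell]|\ll D^{\frac12-\frac1{2(\ell-\kappa)}+\epsilon}$.
\end{theorem}
\begin{proof}
Take $m=1$, $h=6\cdot576^3$ and $\kappa=1/(4h+2)$. Suppose that $M\le|\cQ|/(2h+4)$. Then at least half of the $\bq\in\cQ$ have $h+1$ distinct neighbours $\bq',\bs_1,\dots,\bs_h$ in $\Gamma_0$. Fix a generator $\alpha$ for $(\bq,\bq')$ and generators $\beta_i$ for $(\bq,\bs_i)$. Lemma \ref{lem:triangle} gives (\ref{eqn:base}) and
\begin{equation}\label{eqn:star}
uv_i^2(aa')^\ell+v_i'^2a^{2\ell}+xv_iv_i'a^\ell=u_iv_0^2(ab_i)^\ell\qquad(1\le i\le h).
\end{equation}
The numbers $r_i=-v_i'/v_i$ are distinct by (\ref{eqn:linear}), because $\beta_i/\beta_j\notin k$ for $i\ne j$. There are $O(Y^{(2h+1)\kappa})=O(Y^{1/2})$ choices for the units and for $v_0,v_i,v_i'$. Fixing them, we get a set $\cZ$ of $\gg Y^{1/2-\epsilon}$ solutions $(a,a',b_1,\dots,b_h,x)$ of (\ref{eqn:base}) and (\ref{eqn:star}), with pairwise distinct $a$. Give $x$ weight $\ell$ and the other coordinates weight $1$.

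Let $W$ be a variety of solutions that meets $\cZ$. The field $k(W)$ is algebraic over $k(a,a')$, so $\dim W\le2$. By (\ref{eqn:star}) it is generated by $J=\{a,a',b_1,\dots,b_h\}$. If $a$ is algebraic over $k$, then $|W\cap\cZ|=1$.

Otherwise apply Lemma \ref{lem:slice} to the generators $J$ with $f=a$. We get a curve of genus $g\le\Delta^3$ on which $1\le\deg a\le\Delta$. On this curve the functions $\rho_\pm=(x\pm\theta v_0)/(2a^\ell)$ satisfy
$$\rho_+-\rho_-=\theta v_0a^{-\ell},\qquad(\rho_+-r_i)(\rho_--r_i)=u_i(v_0/v_i)^2(b_i/a)^\ell.$$
One of them, say $\rho$, is non-constant. At least $h-2\Delta$ of the fibres $\rho^{-1}(r_i)$ avoid the zeros and poles of $a$. On such a fibre the other factor of the product is finite and nonzero, so every ramification index is a multiple of $\ell$. The Riemann--Hurwitz formula gives
$$2g-2\ge\Big(\frac{h-2\Delta}2-2\Big)\deg\rho.$$
Thus $h\le2\Delta+4\max\{g,1\}\le6\Delta^3$. So $\mu=\Delta\ge576$ for a suitable $T\subset J$, and $W$ is $\frac18$-good.

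Lemma \ref{lem:count} gives $|\cZ|\ll Y^{1/4+\epsilon}$, a contradiction. Hence $M\gg|\cQ|$.
\end{proof}

\subsection{Arbitrary Rank}
\begin{theorem}[Even Exponent, Over $k$]\label{thm:even}
There is an absolute constant $c>0$ such that, for all $k$, $r\ge1$ and $\ell>1$, the $(\Z/2\Z)^r$-extensions of $k$ have saving $\frac1{2\ell}+c\,\ell^{-3/2}(\log\ell)^{-3}$.
\end{theorem}
\begin{proof}
If (\ref{eqn:R}) holds with $\kappa=1$, use Theorem \ref{thm:large} with the largest admissible $\kappa$. For the finitely many other $\ell$, use Theorem \ref{thm:small}. In both cases $\kappa\ge2c\,\ell^{1/2}(\log\ell)^{-3}$ for a small absolute $c>0$, and
$$\frac1\ell\ge\frac1{2(\ell-\kappa)}\ge\frac1{2\ell}+\frac\kappa{2\ell^2}.$$
This proves the theorem for $r=1$, and Lemma \ref{lem:reduce} gives it for every $r$.
\end{proof}

\end{document}
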